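\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Essential divisors are not computable]{The essential divisors of singularities\\ are not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
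\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
This paper shows that no algorithm determines the exceptional divisors common to all resolutions of a singularity. In every sufficiently large dimension it is undecidable whether a normal isolated singularity has a resolution which is minimal in codimension one, and whether its Nash map is bijective. Whether a given divisor is essential is undecidable even for isolated hypersurface singularities and for Gorenstein terminal singularities. In each case a single one-parameter family suffices. In contrast, the image of the Nash map is proved to be computable for every variety.
\end{abstract}
\maketitle

\section{Introduction}

\noindent
A normal surface singularity has one resolution which governs all the others. Every resolution dominates the minimal one, whose exceptional curves are therefore exactly those that no resolution can avoid.

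From dimension three on, there is usually no resolution dominated by all the others. Ishii and Milman \cite{IM} kept the domination and gave up smoothness: in these dimensions their geometric minimal model is the greatest model dominated by every resolution. It contracts all rational curves in the fibers. Hence it loses every uniruled exceptional divisor over an isolated singularity, even one which is present on all resolutions. The relative minimal models of \cite{BCHM} also lose such divisors, since over a terminal singularity they have no exceptional divisor at all. Thus two questions about a singularity $(X,o)$ remain:

\smallskip
(1) Which exceptional divisors appear on every resolution?

(2) Is there a resolution which has no other exceptional divisors?
\smallskip

\noindent
We call a resolution as in (2) {\sl minimal in codimension one}. Small resolutions and crepant resolutions are examples. Another notion of minimality, for threefolds, is studied in \cite{Chen}.

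Nash \cite{Nash} proposed to approach (1) through arcs. A divisor over $X$ is {\sl essential} if its center on every resolution is an irreducible component of the inverse image of $\Sing X$. The {\sl Nash map} injects the set of irreducible components of the space of arcs through $\Sing X$ into the set of essential divisors. We call the members of its image {\sl Nash divisors}. Nash asked:

\smallskip
(3) Is the Nash map of $(X,o)$ bijective?
\smallskip

The answer to (3) is yes for surfaces \cite{FP} and for toric singularities \cite{IK}, where the essential divisors have a combinatorial description \cite{BG, IK}. In every dimension $\geq 3$ it is sometimes no \cite{IK, dF, JK}. Non-uniruled exceptional divisors \cite{LR}, and more generally the exceptional divisors of a relative minimal model \cite{dFD}, are Nash divisors. These results leave open how to find the essential divisors, or the Nash divisors, of a general singularity.

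This paper shows that, in every sufficiently large dimension, {\sl none of the questions} (1), (2), (3) {\sl can be answered by an algorithm}. It is undecidable whether a given divisor is essential, even over isolated hypersurface singularities and over Gorenstein terminal singularities (Corollary \ref{undecidable}).

We also prove that {\sl the Nash divisors of any variety can be computed} (Theorem \ref{compute}). So the gap between Nash divisors and essential divisors cannot be described by any effective criterion.

The reason is that (1) contains the problem of finding rational points over function fields. To a suitable projective scheme over a function field $K$ we attach a divisor over a singularity. Some resolution avoids this divisor exactly when the scheme has a $K$-point, whereas a point over the algebraic closure of $K$ already prevents it from being a Nash divisor.

The closest earlier result is due to Johnson and Koll\'ar \cite{JK}. For $xy=z^2-g(u_1,\dots,u_r)$ with $g$ of multiplicity $\geq 4$, they show that the divisor of the second blow-up is essential if and only if the initial form of $g$ is not a square. Placing the critical divisor over the singular locus of a first blow-up is the method of \cite{IK, dF, JK}, and \cite{JK} uses a function of order one to compare a resolution with that blow-up. Our coding of the integers is a projective version of the method of Kim and Roush \cite{KR} (see also \cite{Ei}). The algorithm for Nash divisors combines Reguera's curve selection lemma \cite{Re} with Drinfeld's use of Weierstrass division \cite{Dr} (see also \cite{Chiu}).

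In \S 2, we construct a family of projective schemes for which the existence of a rational point is undecidable.

In \S 3, we prove the criterion relating essential divisors to rational points.

In \S 4, we construct the singularities and prove the undecidability of (1), (2) and (3).

In \S 5, we give the algorithm for Nash divisors.

Varieties are over $\bC$, and those given to an algorithm are defined over $\Qb$. A resolution of $(X,o)$ is any proper bimeromorphic morphism from a complex manifold onto a neighbourhood of $o$. A divisor {\sl appears} on a resolution if its center there has codimension one. The resolutions that we construct are algebraic, projective and isomorphic over the smooth locus, and their exceptional sets are divisors. Hence the results stay the same if any of these conditions is added to the definition.

\section{The rational points of a family of projective schemes}

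\begin{say}\label{gamma}
Fix an elliptic curve $C$ over $\bQ$ without complex multiplication, given by an equation $\eta^2=(\text{cubic in }t)$. Let $C_\tau$ be the curve $\eta^2=t(t-1)(t-\tau)$. Fix also a set $\Sigma$ of prime numbers which is recursively enumerable but not recursive, and put
\[
\Gamma=\{\tau\in\bC\setminus\{0,1\}\mid \text{there is an isogeny $C\to C_\tau$ whose degree is in $\Sigma$}\}.
\]
We denote by $\Lambda$ the complement in $\bC$ of a finite set of algebraic numbers, containing $0$, $1$ and all $\tau$ with $C_\tau\simeq C$.

{\sl No algorithm decides whether a given $\tau\in\Lambda\cap\Qb$ belongs to $\Gamma$.} Indeed, for a prime $p$ one can compute $\tau_p\in\Qb$ such that $C_{\tau_p}$ is a quotient of $C$ by a subgroup of order $p$. Since $\operatorname{End}(C)=\bZ$, the isogenies $C\to C_{\tau_p}$ have the degrees $m^2p$. Hence $\tau_p\in\Gamma$ if and only if $p\in\Sigma$. The $\tau_p$ are distinct for the same reason, so almost all of them lie in $\Lambda$.
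\end{say}

\begin{say}\label{family}
By a {\sl family} we mean an algebraic family over $\Lambda$, defined over $\Qb$. We describe the constructions of \S 2 and \S 4 for one value of $\tau$. Each of them, including its general choices, can be made over the infinite field $\Qb(\tau)$, where $\tau$ is an indeterminate. The geometric conditions that we impose (smoothness, connectedness, dimensions, absence of lines, and so on) are constructible. So the construction spreads out to a family satisfying these conditions for every $\tau\in\Lambda$, once finitely many points are removed from $\Lambda$. We remove such points without further mention.
\end{say}

\begin{thm}\label{points}
Let $A=C\times C\times C_\tau$ and $K=\bC(A)$. There is a family of smooth closed subschemes $Z\subset A\times\bP^{n-1}$, with very ample line bundles $\cH$ on $A$, such that for every $\tau\in\Lambda$:

{\rm (i)} the generic fiber $Z_K$ has a $K$-point if and only if $\tau\in\Gamma$;

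{\rm (ii)} the geometric generic fiber is non-empty, has no isolated point and contains no line;

{\rm (iii)} $Z$ lies in the hyperplane $x_n=0$, and its ideal is generated by the sections of $\cH\boxtimes\cO(2)$ vanishing on $Z$.
\end{thm}

Here $Z$ may have components of different dimensions. For the proof we need a lemma. Given morphisms $\varphi:A\to C'$ and $\psi:A\to C''$ with $C',C''\in\{C,C_\tau\}$, write $\varphi\parallel\psi$ if the pull-backs of the invariant $1$-forms are linearly dependent.

\begin{lem}\label{conic}
There is a closed subscheme $\mathcal Q\subset C'\times C''\times\bP^2$, surjective onto $C'\times C''$, such that a morphism $(\varphi,\psi):A\to C'\times C''$ lifts to a rational map $A\dashrightarrow\mathcal Q$ if and only if $\varphi\parallel\psi$.
\end{lem}

\begin{proof}
Write the function $\eta$ on $C'$ as a quotient $h_1'/h_0'$ of sections of a line bundle without common zeros, and likewise on $C''$. Define $\mathcal Q$ by
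\[
h_1'h_0''\,T_1^2+h_0'h_1''\,T_2^2=h_0'h_0''\,T_0^2 .
\]
If $\varphi\parallel\psi$, the image of $(\varphi,\psi)$ is a point or a curve. By Tsen's theorem the conic has a point over the function field of this image.

Otherwise $(\varphi,\psi)$ is smooth and surjective. As $\eta$ has a simple zero, $s_1=\eta\circ\varphi$ and $s_2=\eta\circ\psi$ belong to a local coordinate system $(s_1,s_2,s_3)$ at some point of $A$. Consider the lexicographic valuation $K^*\to\bZ^3$ for these coordinates. The non-zero terms of $s_1T_1^2+s_2T_2^2=T_0^2$ have distinct values modulo $2\bZ^3$, so there is no non-trivial solution in $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}]
By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Ma}, there is a finite system of equations in $a_0,\dots,a_m$, of the forms
\[
a_i=1,\qquad a_i+a_j=a_k,\qquad a_ia_j=a_k,
\]
such that $\Sigma$ is the set of values of $a_0$ in its integer solutions.

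Let $z_1,z_2,z_3$ be the projections of $A$. We impose conditions on unknown morphisms $\varphi_i,\varphi_i':A\to C$ $(0\leq i\leq m)$, $\chi:A\to C$ and $\theta:A\to C_\tau$. Each of them is a homomorphism up to a translation. Translations do not affect $\parallel$, so we omit them from the formulas. The conditions
\[
\varphi_i\parallel z_1,\qquad \varphi_i'\parallel z_2,\qquad \varphi_i+\varphi_i'\parallel z_1+z_2
\]
say that $\varphi_i=a_iz_1$ and $\varphi_i'=a_iz_2$ for an integer $a_i$. The three kinds of equations are then expressed, respectively, by
\[
\varphi_i-z_1\parallel z_2,\qquad \varphi_i+\varphi_j-\varphi_k\parallel z_2,\qquad \varphi_i+z_2\parallel\varphi_k+\varphi_j' .
\]
Finally we impose
\[
\theta\parallel z_2,\qquad \chi\parallel z_3,\qquad \theta+z_3\parallel\varphi_0'+\chi .
\]
The first two of these say that $\theta=\lambda z_2$ and $\chi=\mu z_3$ for homomorphisms $\lambda:C\to C_\tau$ and $\mu:C_\tau\to C$. The third says that $a_0z_2+\mu z_3$ vanishes on the abelian subvariety $z_3=-\lambda z_2$, that is, $a_0=\mu\lambda$. Thus all the conditions can be satisfied if and only if multiplication by some $p\in\Sigma$ factors through $C_\tau$. In such a factorization $\deg\lambda\cdot\deg\mu=p^2$, and $C_\tau\not\simeq C$ gives $\deg\lambda=p$. Conversely an isogeny of degree $p$ and its dual give a factorization. So the conditions can be satisfied if and only if $\tau\in\Gamma$.

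On $A\times C^{2m+3}\times C_\tau$, pull back one copy of $\mathcal Q$ for each condition, and let $Z_0$ be the reduced fiber product of these. It is projective and surjective onto $A$. Every rational map from $A$ to an elliptic curve is a morphism, so by Lemma \ref{conic} the generic fiber of $Z_0\to A$ has a $K$-point if and only if $\tau\in\Gamma$.

Put $Z_{i+1}=\Sing Z_i$, with the reduced structure, and take projective resolutions $\tilde Z_i\to Z_i$ which are isomorphic over the smooth loci. Every point of $Z_0$ lifts to some $\tilde Z_i$ without extension of its residue field. Hence $Z=(\coprod_i\tilde Z_i)\times\bP^1$ satisfies (i), and its generic fiber is non-empty without isolated points.

Embed $Z$ in $A\times\bP^l$ over $A$. Choose $\cH$ and $e\geq2$ so that its ideal is generated by sections of $\cH\boxtimes\cO(e)$. Then embed $\bP^l$ in $\bP^{n-2}$ by the $e$-th Veronese map, and regard $\bP^{n-2}$ as the hyperplane $x_n=0$ in $\bP^{n-1}$. The Veronese variety contains no line and its ideal is generated by quadrics. This gives (ii) and (iii).
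\end{proof}

\begin{cor}\label{form}
There is a family of non-zero forms $P$ of degree $\geq2$ in at least two variables, with coefficients in $\bC[t_1,t_2,t_3]$, such that $P$ has a non-trivial zero over $\bC(t_1,t_2,t_3)$ if and only if $\tau\in\Gamma$.
\end{cor}

\begin{proof}
Let $(t_i,\eta_i)$ be the coordinates on the $i$-th factor of $A$. The eight square-free monomials in $\eta_1,\eta_2,\eta_3$ form a basis of $K$ over $\bC(t_1,t_2,t_3)$. Expand the variables and the quadratic equations of $Z_K$ in this basis, and clear denominators. We obtain quadratic forms $G_1,\dots,G_l$ in $8n$ variables, not all zero, which have a common non-trivial zero if and only if $\tau\in\Gamma$. Put $P=\sum_{j=1}^l t_1^jG_j^l$. At any vector over $\bC(t_1,t_2,t_3)$, the non-zero summands have distinct orders in $t_1$. Hence $P$ vanishes there only if every $G_j$ does.
\end{proof}

\section{Essential divisors and rational points}

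\begin{say}\label{model}
In this section $K$ is the function field of any variety. Let $P_1,\dots,P_r\in K[x_1,\dots,x_n]$ be forms of the same degree $d\geq2$, defining a non-empty subscheme $Z_K\subset\bP^{n-1}_K$. Take a smooth affine variety $\Spec R$ with function field $K$ such that $R$ contains their coefficients. Define
\[
M=\Spec R[u,x_1,\dots,x_n,y_1,\dots,y_r],\qquad y_j=P_j(x)/u,
\]
where the ring is a subring of $K(u,x_1,\dots,x_n)$. Let $M_0\simeq\Spec R$ be the subscheme $u=x=y=0$. The formulas $x_i=u\xi_i$ and $y_j=u^{d-1}P_j(\xi)$ define a birational morphism
\[
M'=\Spec R[u,\xi_1,\dots,\xi_n]\longrightarrow M,
\]
under which the inverse image of $M_0$ is the divisor $u=0$.
\end{say}

\begin{defn}\label{carry}
Let $\bar X\subset\bA^{N+1}$ be a variety which is smooth outside the origin. Let $X_1$ be its blow-up at the origin, $F\subset\bP^N$ the exceptional divisor and $B\subset F$ a subvariety. We say that $(\bar X,B)$ {\sl carries} $Z_K$ if the following hold:

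(C1) $F$ contains no line;

(C2) there are an open set $U\subset X_1$ meeting $B$ and a smooth morphism $\rho:U\to M$ such that $F\cap U=\rho^{-1}(u=0)$ and $B\cap U=\rho^{-1}(M_0)$ as schemes;

(C3) if $Z_K$ has a point over the extension $\bC(B)$ of $K$ given by $\rho$, then it has a $K$-point.

We may shrink $\Spec R$ and $U$, and we write $u,x_i,y_j$ also for the pull-backs of these functions. The variety $U'=U\times_MM'$ is smooth and birational to $\bar X$. The {\sl associated divisor} is
\[
E=\{u=0\}=(B\cap U)\times\bA^n\subset U'.
\]
We denote by $X$ the normalization of $\bar X$ and by $o\in X$ the center of $E$.
\end{defn}

\begin{thm}\label{criterion}
Assume that $(\bar X,B)$ carries $Z_K$ and that $o$ is a singular point of $X$.

{\rm (i)} $E$ is not a Nash divisor.

{\rm (ii)} If $Z_K$ has a $K$-point, then $E$ is not essential.

{\rm (iii)} If $Z_K$ has no $K$-point, then $E$ appears on every resolution.

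{\rm (iv)} Assume that $Z_K$ is smooth and geometrically has no isolated point and no line. If $E$ does not appear on a resolution $Y$, then $Y\dashrightarrow X_1$ contracts a divisor which meets the fiber over $o$.
\end{thm}

By \cite[Theorem 3.4]{IM}, every resolution factors through $X_1$ if $F$ contains no rational curve. We need a variant of this, which shows that at certain points only lines matter.

\begin{lem}\label{lines}
Assume {\rm (C1)}. Let $Y$ be a resolution of $(X,o)$ and $w\in Y$ a point over $o$. If one of the coordinates $z_0,\dots,z_N$ of $\bA^{N+1}$ has non-zero differential at $w$, then $Y\dashrightarrow X_1$ is holomorphic at $w$.
\end{lem}

\begin{proof}
We may take $z_0$ as the first of local coordinates at $w$. It is enough to show that every $z_i$ vanishes on the hypersurface $z_0=0$ near $w$, because then $z_i/z_0$ is holomorphic.

Suppose not. Take a holomorphic arc $t\mapsto(0,\gamma(t))$ through $w$ in this hypersurface along which some $z_i$ is not identically zero, and let $\mu\geq1$ be the least order of the $z_i$ along it. For $\lambda\in\bC$ we have
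\[
z_i(\lambda t^\mu,\gamma(t))=(a_i+\lambda c_i)t^\mu+O(t^{\mu+1}),\qquad c_i=\frac{\partial z_i}{\partial z_0}(w).
\]
Here $a\neq0$, $a_0=0$ and $c_0=1$, so the points $[a+\lambda c]$ are dense in a line of $\bP^N$. They are tangent directions of arcs on $\bar X$ at the origin, and hence lie in $F$. This contradicts (C1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We write $P_j(b;x)$ to show the dependence on $b\in\Spec R$.

(i) Let $\alpha$ be the generic arc of $U'$ centered on $E$, taken over an algebraic closure $L$ of its residue field. Along $\alpha$ the function $u(t)$ has order one, $x(0)=0$, and $b(0)$ is the generic point of $\Spec R$. Since $Z_K$ is non-empty, there is $z\in L^n\setminus\{0\}$ with $P_j(b(0);z)=0$ for all $j$. The series $P_j(b(t);x(t)+sz)$ vanishes for $t=0$, so it is divisible by $u(t)$ in $L[[s,t]]$. Hence $(b(t),u(t),x(t)+sz)$ defines a morphism $\Spec L[[s,t]]\to M$.

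As $\rho$ is smooth, this lifts to a morphism to $U$ which agrees with $\alpha$ for $s=0$. The composite to $\bar X$ is dominant, so it lifts to $X$, and it maps $t=0$ to $o$. We obtain an arc over $L((s))$ through $o$ which specializes to $\alpha$. It differs from $\alpha$ as a point of the arc space, since some $x_i$ has order zero along it. So $\alpha$ is not the generic point of a component of the space of arcs through $o$.

(ii) After a linear change of the $x_i$ over $K$, we may assume that $(1:0:\dots:0)\in Z_K$. Then every $P_j$ lies in the ideal $(x_2,\dots,x_n)$. Hence the chart of the blow-up of the ideal $(u,x_2,\dots,x_n)$ on $M$ in which $u$ is a generator is
\[
M''=\Spec R[u,x_1,\xi_2,\dots,\xi_n].
\]
Blow up $X_1$ along the closure of the subscheme $u=x_2=\dots=x_n=0$ of $U$. This center lies in $F$, and the blow-up contains the smooth variety $U''=U\times_MM''$ as an open set. Resolve it projectively without changing its smooth locus. We obtain a projective resolution of $X$, isomorphic over $\bar X\setminus\{0\}$, which contains $U''$. On $U''$ the center of $E$ is $\{u=x_1=0\}$. It has codimension two and lies in the divisor $\{u=0\}$, which is mapped to the origin. Thus $E$ is not essential.

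(iii) Let $Y$ be a resolution on which the center $W$ of $E$ has codimension $c\geq2$. We shall find a $K$-point of $Z_K$.

Let $\psi:U'\dashrightarrow Y$ be the natural meromorphic map, defined near $E$. Take a general point $p\in E$, so that $\psi$ is holomorphic at $p$ and $w=\psi(p)$ is a smooth point of $W$. By (C2), the coordinates of $\bA^{N+1}$ generate the ideal $(u)$ on $U'$. So one of them has non-zero differential at $p$, and therefore at $w$. By Lemma \ref{lines}, a neighbourhood of $w$ maps holomorphically to $U$, and there $W$ maps into $B$. In particular $b,u,x_i,y_j$ are holomorphic at $w$, and $u$ and the $x_i$ vanish on $W$.

Since $du\neq0$ at $p$, there are local coordinates $(w',s_1,\dots,s_c)$ at $w$ with $s_1=u$ and $W=\{s=0\}$. Write
\[
x\equiv\sum_{k=1}^c s_k\,\ell_k(w')\mod (s_1,\dots,s_c)^2,
\]
where the $\ell_k$ take values in $\bC^n$. Near $p$ we have $\psi^*s_k=u\zeta_k$ with $\zeta_k$ holomorphic. Dividing by $u$ and restricting to $E$, we get
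\[
\xi=\ell_1(w')+\sum_{k=2}^c\zeta_k\,\ell_k(w').
\]
The projection $E\to B$ is also a function of $w'$. Hence the map $(w',\zeta_2,\dots,\zeta_c)$ on $E$ has a holomorphic left inverse near $p$. As it has $\dim E$ components, it is a coordinate system. Therefore $(w',u,\zeta_2,\dots,\zeta_c)$ are coordinates on $U'$ at $p$, and
\begin{equation}\label{chart}
\psi(w',u,\zeta_2,\dots,\zeta_c)=(w',u,u\zeta_2,\dots,u\zeta_c).
\end{equation}
It also follows that the kernel $\Pi_p$ of $d(\psi|_E)$ at $p$ is tangent to the factor $\bA^n$ of $E$ and has the basis $\ell_2(w),\dots,\ell_c(w)$.

On the hypersurface $u=0$ of $Y$ we have $P_j(b;x)=uy_j=0$. Restrict this identity to a line through $w$ on which $w'$ is constant and $s_1=0$, and take the term of degree $d$. We find
\begin{equation}\label{cone}
P_j(b(p);z)=0\qquad\text{for all $z\in\Pi_p$ and all $j$.}
\end{equation}

Take a smooth projective model of $E$ on which $\psi|_E$ becomes holomorphic. The kernel of its differential is a non-zero coherent subsheaf of the tangent sheaf, and is algebraic by GAGA. A non-zero rational section of it has the form $\sum z_i\,\partial/\partial\xi_i$ with $z_i\in\bC(E)=\bC(B)(\xi_1,\dots,\xi_n)$. By \eqref{cone}, $(z_1:\dots:z_n)$ is a point of $Z_K$. Giving the $\xi_i$ general complex values, we obtain a point over $\bC(B)$, and then a $K$-point by (C3).

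(iv) We keep the notation of (iii). Shrink $\Spec R$ so that the $P_j$ define a smooth family over it whose fibers have no isolated point and no line. Then \eqref{cone} gives $c=2$.

After shrinking $U$, take a regular form $\Omega'$ on $U$ which is the product of a generator of the canonical sheaf of $\Spec R$ and a lift of a generator of $\det\Omega_{U/M}$. Put
\[
\Omega=du\wedge dx_1\wedge\dots\wedge dx_n\wedge\Omega'.
\]
This form has no zero on $U\setminus F$, and it has order $n$ along $E$ because $x_i=u\xi_i$.

Where $x\neq0$, the variety $M$ is a chart of the blow-up of $\Spec R[u,x]$ along the smooth center $u=P_1=\dots=P_r=0$. The components of this center have codimension at most $n-1$, since $Z_K$ has no isolated point. So $U$ is smooth where $x\neq0$, and there $\Omega$ has order at most $n-2$ along each component of $F$.

Suppose that $Y\dashrightarrow X_1$ contracts no divisor through $w$. The function $x$ is not identically zero on the divisor $\{u=0\}$ of $Y$, as $\ell_2(w)\neq0$. So a general point of any divisor through $w$ goes to a smooth point of $U$, and the map is a local isomorphism there. Hence the divisor of $\Omega$ near $w$ is $a\cdot\{u=0\}$ with $a\leq n-2$. By \eqref{chart} with $c=2$, the order of $\Omega$ along $E$ is $a+1<n$, a contradiction.
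\end{proof}

\section{The undecidability of essential divisors and of minimal resolutions}

\begin{thm}\label{main}
In every sufficiently large dimension there are three families of normal isolated singularities $(X_\tau,o)$, $\tau\in\Lambda$, each with a family of divisors $E_\tau$ over $o$, such that:

{\rm (i)} $E_\tau$ is never a Nash divisor;

{\rm (ii)} if $\tau\in\Gamma$, then $E_\tau$ is not essential;

{\rm (iii)} if $\tau\notin\Gamma$, then $E_\tau$ appears on every resolution.

The first family consists of hypersurface singularities, and the second of Gorenstein terminal singularities. In the third family the following are equivalent:

{\rm (a)} $\tau\in\Gamma$;

{\rm (b)} the Nash map of $(X_\tau,o)$ is bijective;

{\rm (c)} no resolution of $(X_\tau,o)$ is minimal in codimension one.
\end{thm}

Together with \ref{gamma}, this gives the following.

\begin{cor}\label{undecidable}
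In every sufficiently large dimension, there is no algorithm for any of the following problems.

{\rm (1)} Decide whether a given divisor over an isolated hypersurface singularity is essential, or whether it appears on every resolution. The same holds for isolated Gorenstein terminal singularities.

{\rm (2)} Decide whether a normal isolated singularity has a resolution which is minimal in codimension one.

{\rm (3)} Decide whether the Nash map of a normal isolated singularity is bijective.
\end{cor}

\begin{proof}[Proof of Theorem \ref{main} for the first two families]
Let $K=\bC(t_1,t_2,t_3)$, let $P(t_1,t_2,t_3;x_1,\dots,x_n)$ be the form of Corollary \ref{form}, and put $Z_K=\{P=0\}$. Then $M$ is the hypersurface $uy=P$. Take an integer $d'$ at least as large as the degree of $P$ in the $t_i$, and an integer $N\geq n+5$. For forms $T_0,\dots,T_3,x_1,\dots,x_n$ of one degree $e$ in the variables $z_0,\dots,z_N$, put
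\[
f=T_0^{d'}P(T_1/T_0,T_2/T_0,T_3/T_0;x_1,\dots,x_n).
\]
Let $g$ be a general form of degree $\deg f+k$. By Bertini's theorem the hypersurface $\{f=g\}\subset\bA^{N+1}$ is smooth outside the origin. We make two choices.

\smallskip
{\sl First family.} The forms $T_i,x_i$ are general of degree $e\geq2N-2$, $k=1$, and $\bar X=\{f=g\}$.

{\sl Second family.} The forms $T_i,x_i$ are distinct coordinates, $k=2$, and $\bar X=\{f=g\}/\pm1$, embedded by the quadratic monomials. We take $N$ large and choose the parity of $d'$ so that $N-\deg f$ is odd and at least $3$.
\smallskip

In both cases $X=\bar X$ is a normal isolated singularity of dimension $N$. Its blow-up $X_1$ lies in the total space of $\cO_{\bP^N}(-k)$. On the chart $z_0\neq0$, with fiber coordinate $u=z_0^k$ and with the forms dehomogenized, it is given by $f=ug$. Thus $F=\{f=0\}$. Put
\[
B=\{x_1=\dots=x_n=g=0\}\subset F.
\]
This is a smooth connected complete intersection. We check that $(\bar X,B)$ carries $Z_K$.

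In the second case (C1) holds because $F$ lies in a Veronese variety. In the first case, fix a line and $e+1$ points on it. The values of the $T_i$ and $x_i$ at these points can be prescribed arbitrarily. So the choices of forms for which $F$ contains the line have codimension at least $e+1$. The lines of $\bP^N$ depend on $2N-2<e+1$ parameters, and (C1) follows.

The hypersurfaces $T_0=0,\dots,T_3=0$ meet $B$ transversally in a non-empty set. The blow-up of $B$ along this set is smooth and maps to $\bP^3$ by $(T_0:\dots:T_3)$, and any exceptional fiber is a section. Hence $B$ dominates $\bP^3$, and $\bC(B)$ is the function field of a smooth $K$-variety with a $K$-point. The Lang--Nishimura lemma \cite{Ni} says that a proper $K$-scheme which receives a rational map from such a variety has a $K$-point. This is (C3).

The functions $t_i=T_i/T_0$, $u$, $x_i$ and $y=g/T_0^{d'}$ have independent differentials on the total space of $\cO_{\bP^N}(-k)$ at a general point of $B$. Near this point $X_1$ is defined by $uy=P(t;x)$. This is (C2). Now (i)--(iii) follow from Theorem \ref{criterion} and Corollary \ref{form}.

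It remains to study the singularity in the second case. The residue of $dz_0\wedge\dots\wedge dz_N/(f-g)$ is invariant under $\pm1$, since $N+1-\deg f$ is even. So $K_X$ is Cartier. In the above chart this form has the factor $z_0^{N-\deg f}dz_0=\frac12u^a\,du$, where $a=(N-\deg f-1)/2\geq1$. Hence $K_{X_1/X}=aF$.

The variety $X_1$ is smooth where $g\neq0$. Where $g=0$, take $g$ as one of the local coordinates of $\bP^N$ and write $f=gf_1+f_0$, with $f_0\neq0$ a function of the other coordinates. The equation of $X_1$ becomes $(u-f_1)g=f_0$. This is smooth or a normal singularity of type $cA$, and so is canonical \cite[1.42]{Ko}. Every divisor over $o$ has its center in the Cartier divisor $F$, so its discrepancy over $X$ is at least $a$. Thus $X$ is terminal, and it is Gorenstein because $K_X$ is Cartier.
\end{proof}

For the third family we must control all the other exceptional divisors. Let $A$, $K$, $Z$ and $\cH$ be as in Theorem \ref{points}, and let $P_1,\dots,P_r$ be a basis of the sections of $\cH\boxtimes\cO(2)$ vanishing on $Z$. We form $M$ as in \ref{model} over any affine open set $\Spec R\subset A$ on which $\cH$ is trivialized.

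\begin{lem}\label{resolve}
Let $\tilde M\to M$ be the blow-up of the product of the ideals $(u,x)$ and $(u,x,y)$. Then $\tilde M$ is smooth. The inverse image $V$ of $M_0$ is a smooth divisor with connected fibers over $\Spec R$. The locus where $\tilde M\to M$ is not quasi-finite lies in the union of $V$ and a closed set of codimension $\geq2$.
\end{lem}

\begin{proof}
Regard $\bP^{n-1}$ as the hyperplane $x_0=0$ of $\bP^n$, and let $V$ be the blow-up of $\Spec R\times\bP^n$ along $Z$. It is smooth and has connected fibers over $\Spec R$. The quadrics
\[
x_0^2,\ x_0x_1,\ \dots,\ x_0x_n,\ P_1,\ \dots,\ P_r
\]
generate the ideal of $Z$. So $V$ is the closure in $\Spec R\times\bP^n\times\bP^{n+r}$ of the graph of the map which they define. On the other hand, $\tilde M$ is the closure of the graph of $(u:x)$ and $(u:x:y)$ on $M$. Comparing the parts where $u\neq0$, we see that $\tilde M$ is the total space of the pull-back of $\cO_{\bP^{n+r}}(-1)$ to $V$, and that the inverse image of $M_0$ is the zero section.

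It remains to show that $V\to\Spec R\times\bP^{n+r}$ is quasi-finite outside codimension two. Let $H_0,H_n\subset V$ be the strict transforms of $x_0=0$ and $x_n=0$. Outside $H_0$, the sections $x_0x_i$ $(0\leq i\leq n)$ do not all vanish, and they determine the point of $\bP^n$. By Theorem \ref{points} (iii), the $x_nx_i$ $(0\leq i\leq n)$ are $R$-linear combinations of our quadrics, and they do the same outside $H_n$. So the map is quasi-finite outside $H_0\cap H_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for the third family]
Take an abelian variety $T$ over $\Qb$ of dimension at least $n+r+3$, and put $S=A\times T$ and $A_0=A\times\{0\}$. Let $\cN$ be the exterior product of $\cH$ and a very ample line bundle on $T$, and put
\[
\cE=\cN^{\oplus n}\oplus(\cH\otimes\cN^{\otimes3})^{\oplus r}.
\]
Denote the fiber coordinates of $\cN^{-1}\oplus\cE$ by $(u,x,y)$. In its total space, let $\cM$ be the closure of $\{u\neq0,\ uy_j=P_j(x)\}$, and let $\tilde\cM$ be the blow-up of $(u,x)(u,x,y)$ on $\cM$. Locally on $S$, these are the pull-backs of $M$ and $\tilde M$ under $S\to A$.

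Let $\sigma$ be a general section of $\cE$ vanishing on $A_0$. Define
\[
Y=\{(x,y)=\sigma\}\subset\tilde\cM,\qquad B=\{\sigma=0\}\subset S,
\]
and identify $S$ with the zero section of $\cN^{-1}$. Then $Y$ maps projectively to the total space of $\cN^{-1}$, and this map is an embedding where $u\neq0$. Let $E_Y\subset Y$ be the inverse image of $B$. We claim that $Y$ is smooth, that $B$ and $E_Y$ are smooth and connected, and that the map is quasi-finite outside the union of $E_Y$ and a set of codimension $\geq2$.

The sections vanishing on $A_0$ generate $\cE\otimes\mathcal I_{A_0}$. So, at each point of $A_0$, the derivative of such a section in the direction of $T$ is an arbitrary linear map to the fiber of $\cE$. The non-surjective maps have codimension $\dim T-n-r+1>\dim A_0$. Hence the derivative of $\sigma$ is surjective everywhere on $A_0$. It follows that, near any point of $A_0$, the morphism
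\begin{equation}\label{smooth}
(b,u,\sigma):\ \cN^{-1}\longrightarrow\Spec R\times\bA^{1+n+r}
\end{equation}
given by local trivializations is smooth, and $Y$ is the pull-back of $\tilde M$ by it. So near $A_0$ the assertions on smoothness and codimension follow from Lemma \ref{resolve}. Away from $A_0$ our sections generate $\cE$, and these assertions follow from the same lemma and Bertini's theorem. Finally, $B$ is connected as a complete intersection of ample divisors of positive dimension, and $E_Y\to B$ has connected fibers. This proves the claim.

Replace $Y$ by its connected component containing $E_Y$, and let $X_1\subset\cN^{-1}$ be its image. Let $\bar X$ be the image of $X_1$ in the affine cone over $S$, embedded by $\cN$. Then $\bar X$ is smooth outside the origin, $X_1$ is its blow-up there, and $F\subset S$. Its dimension is $\dim T+4-r$, which can be any large number.

The pair $(\bar X,B)$ carries $Z_K$. Indeed, (C1) holds because $S$ is an abelian variety, and \eqref{smooth} gives (C2). The morphism $B\to A$ has the section $A_0$, so the Lang--Nishimura lemma gives (C3). The associated divisor $E$ is $E_Y$, because $M'$ is the chart of $\tilde M$ in which $u$ generates both ideals.

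Now $Y$ is a resolution of the normalization $X$. Its fiber over $o$ is a connected component of the divisor $u=0$. Let $F_1,\dots,F_m$ be the irreducible components of this fiber other than $E$. We have $m\geq1$, since on $\tilde M$ the function $u$ also vanishes over $H_0\subset V$. By the claim, each $F_i$ is generically finite over its image in $S$, and so is not uniruled. In particular $o$ is a singular point. Theorems \ref{criterion} and \ref{points} now give (i)--(iii).

A non-uniruled exceptional divisor of a resolution of a complex variety is a Nash divisor \cite{LR}. Hence every $F_i$ is a Nash divisor. The essential divisors are among $E,F_1,\dots,F_m$. So the Nash map is bijective if and only if $E$ is not essential, which proves that (a) and (b) are equivalent.

The fibers of the normalization of $X_1$ over $X$ contain no rational curve, so every resolution factors through it \cite[Theorem 3.4]{IM}. The $F_i$ are divisors on this normalization, and hence appear on every resolution. If $\tau\notin\Gamma$, then so does $E$, and $Y$ is minimal in codimension one.

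Let $\tau\in\Gamma$, and suppose that a resolution $Y'$ is minimal in codimension one. By (ii), $E$ does not appear on $Y'$. By Theorem \ref{criterion} (iv), some exceptional divisor of $Y'$ is contracted by $Y'\dashrightarrow X_1$. It must appear on $Y$. But the only divisor contracted by $Y\to X_1$ is $E$, a contradiction. Thus (a) and (c) are equivalent.
\end{proof}

\begin{rem}
The set $\Gamma\cap\Lambda$ is countably infinite. So the bijectivity of the Nash map, and the existence of a resolution minimal in codimension one, are not constructible conditions in algebraic families.
\end{rem}

\begin{rem}
The dimensions obtained here are large, and nothing is claimed about threefolds. We also do not settle whether one can decide the existence of a resolution dominated by all the others. In dimension $\geq3$, this means a resolution with no rational curve in its fibers \cite[Theorems 3.3 and 3.4]{IM}.
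\end{rem}

\section{The computation of Nash divisors}

\begin{thm}\label{compute}
There is an algorithm which, given a variety $X$ over $\Qb$, finds all Nash divisors over $X$.
\end{thm}

We reduce the problem to a closure relation in a scheme of finite type.

\begin{say}\label{finite}
Let $X\subset\bA^N$ be an affine variety of codimension $c$, and let $E$ be a prime divisor lying over $\Sing X$ on an algebraic resolution $Y$. Let $\alpha$ be the image in the arc space of $X$ of the generic arc of $Y$ centered on $E$. The order along $\alpha$ is the valuation $v=\ord_E$. The divisor $E$ is a Nash divisor if and only if no other arc through $\Sing X$ specializes to $\alpha$.

Take an affine open set $Y^\circ\subset Y$ meeting $E$, and non-zero regular functions $h,a_0,\dots,a_l$ on $X$, such that the $a_i/h$ generate the coordinate ring of $Y^\circ$ and $a_0/h$ defines $E$ there. Put $\cS=\{h,a_0,\dots,a_l\}$. For an arc $\beta$ specializing to $\alpha$ we have
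\begin{equation}\label{differ}
\beta\neq\alpha\iff \ord_\beta(a)<v(a)\ \text{ for some } a\in\cS.
\end{equation}
Indeed, $\ord_\beta\leq v$ on all regular functions. If equality holds on $\cS$, then $\beta$ lifts to an arc of $Y^\circ$ centered on $E$. It is then a specialization of $\alpha$, and hence equal to $\alpha$. The other implication is clear.

Choose polynomials $f=(f_1,\dots,f_c)$ vanishing on $X$ and a $c\times c$ minor $\Delta$ of their Jacobian matrix which is not identically zero on $X$. Put $e=v(\Delta)$, take an integer $m$ greater than all $v(a)$ with $a\in\cS$, and lift the members of $\cS$ to polynomials.

Let $\cW$ be the affine scheme of pairs $(q,w)$, where $q$ is a monic polynomial of degree $e$ in $t$, and $w$ is an $N$-tuple of polynomials of degree $<m+2e$ in $t$, such that
\[
\Delta(w)\equiv0\mod q,\qquad f(w)\equiv0\mod t^mq^2 .
\]
Let $\cW'\subset\cW$ be the locally closed subset where $w(0)\in\Sing X$ and $a(w)\not\equiv0$ modulo $t^{v(a)}$ for some $a\in\cS$. Let $J\subset\cW$ be the closure of the point $(t^e,\ \alpha\bmod t^{m+2e})$.
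\end{say}

\begin{prop}\label{closure}
$E$ is a Nash divisor if and only if $J$ is not contained in the closure of $\cW'$.
\end{prop}

\begin{proof}
Suppose that $E$ is not a Nash divisor. The curve selection lemma \cite[Corollary 4.8]{Re} gives an extension $L$ of the residue field of $\alpha$ and a morphism $\omega:\Spec L[[s,t]]\to X$ such that $\omega(0,t)=\alpha$, $\omega(s,0)\in\Sing X$, and the arc defined by $\omega$ over $L((s))$ differs from $\alpha$. By Weierstrass preparation, $\Delta(\omega)$ is a unit times a distinguished polynomial $q\in L[[s]][t]$ of degree $e$. Let $w$ be the remainder of $\omega$ under Weierstrass division by $t^mq^2$. Then $(q,w)$ is an $L[[s]]$-valued point of $\cW$. Its closed point maps to the generic point of $J$. Its generic point maps into $\cW'$, by \eqref{differ} and the congruence $w\equiv\omega$ modulo $t^m$. So $J$ lies in the closure of $\cW'$.

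Conversely, suppose that $J$ lies in this closure. As $\cW$ is of finite type, there are a field $L$ and a point $(q,w)\in\cW(L[[s]])$ whose closed point maps to the generic point of $J$ and whose generic point maps into $\cW'$. After enlarging $L$, we may assume that $\alpha$ is defined over $L$, that $q(0,t)=t^e$, and that
\[
\alpha=w(0,t)+t^{m+2e}\gamma(t),\qquad\gamma\in L[[t]]^N.
\]
Put $\omega'=w+t^mq^2\gamma$, so that $\omega'(0,t)=\alpha$. The series $\Delta(\omega')$ is divisible by $q$, and the quotient is a unit because $\Delta(\alpha)$ has order $e$. The series $f_i(\omega')$ are divisible by $t^mq^2$ and vanish for $s=0$. Therefore
\[
f_i(\omega')\in st^m\Delta(\omega')^2L[[s,t]].
\]
By Newton's lemma in the complete ring $L[[s,t]]$, there is a zero $\omega$ of $f$ which is congruent to $\omega'$ modulo $st^m\Delta(\omega')$. In particular $\omega(0,t)=\alpha$, and $\omega\equiv w$ modulo $t^m$.

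The polynomials vanishing at $\omega$ form a prime ideal containing the $f_i$. This ideal is contained in the ideal of $X$, since $\alpha$ is dominant. As $X$ is an irreducible component of $\{f=0\}$, the two ideals are equal, and $\omega$ maps to $X$. By the definition of $\cW'$, the arc given by $\omega$ over $L((s))$ passes through $\Sing X$ and differs from $\alpha$. It specializes to $\alpha$, so $E$ is not a Nash divisor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compute}]
By constructive desingularization \cite{BM}, find a resolution $Y\to X$ on which the inverse image of $\Sing X$ is a divisor. Every Nash divisor is one of its components. To test a component $E$, replace $X$ by an affine open set meeting the center of $E$. The data of \ref{finite} can be computed over $\Qb$. In particular, $J$ is the closure of the image of the variety of $(m+2e-1)$-jets of $Y$ centered on $E$. The condition of Proposition \ref{closure} is then decided by elimination.
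\end{proof}

\begin{cor}
In every sufficiently large dimension, no algorithm computes the number of essential divisors over a normal isolated singularity.
\end{cor}

\begin{proof}
By Theorem \ref{compute}, such an algorithm would decide whether the Nash map is bijective, contrary to Corollary \ref{undecidable}.
\end{proof}

\end{document}
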